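# Subsampled random convolutions are optimal restricted isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m=C\varepsilon^{-2}s\log(en/s)$ random samples of a random convolution give the restricted isometry property of order $s$ and accuracy $\varepsilon$. This is the bound for Gaussian matrices. For filters with random phases it holds for all $s,n,\varepsilon$. For filters with independent subgaussian entries it holds for $s\le c\varepsilon^2n/\log^4n$. Thus optimal restricted isometries with $O(n\log n)$ multiplication exist at every sparsity, and not only up to about $\sqrt n$. As an application we construct an $O(n\log n)$-time embedding that attains the Gaussian target dimension in the Johnson–Lindenstrauss lemma and in Gordon's theorem, for all parameters.

## 1. Introduction

A matrix $\Phi$ with $n$ columns has the *$(s,\varepsilon)$-restricted isometry property* (RIP) if
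$$\big|\|\Phi v\|_2^2-\|v\|_2^2\big|\le\varepsilon\|v\|_2^2\qquad\text{for all $s$-sparse }v.$$
The $(2s,1/2)$-RIP implies stable and robust recovery of all $s$-sparse vectors by $\ell_1$-minimization. A normalized Gaussian matrix with $m$ rows has the $(s,\varepsilon)$-RIP with high probability when
$$m\ge C\varepsilon^{-2}s\log(en/s).\tag{1}$$
For fixed small $\varepsilon$, this order is necessary for every matrix. See [FR] for these facts. A basic question in compressed sensing is whether structured matrices with fast multiplication can achieve (1).

### Previous results

Let $P_\Omega$ be restriction to the coordinates in $\Omega\subset[n]$. For the subsampled convolution $v\mapsto P_\Omega(\xi*v)$ at fixed accuracy, the following numbers of rows were known to suffice, up to constants.

| Source | Setting | Rows |
|---|---|---|
| Romberg [Ro] | random phases, random $\Omega$ | $s\,\mathrm{polylog}(n)$ |
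| Krahmer–Mendelson–Rauhut [KMR] | subgaussian $\xi$, any $\Omega$ | $s\log^2s\log^2n$ |
| Huang–Pang–Xu [HPX] | bounded $\xi$, random $\Omega$, $s\lesssim n/\log^4n$ | $s\log^2s\log n$ |

Mendelson, Rauhut and Ward [MRW] studied the weaker robust null space property for random $\Omega$. They obtained $s\log(en/s)$ rows for $s\lesssim\sqrt{n/\log n}$. For larger $s\lesssim n/\log^4n$ they lose a factor of up to $\log^2s\log\log s$, and they left open whether this loss is needed.

For subsampled Fourier and Hadamard matrices, a line of work including [RV, HR] led to the bound $s\log(2s)\log(en/s)$ of Burstein, Iosevich and Krause [BIK]. The extra logarithm is necessary for Walsh matrices [BLLMR]. Other fast constructions either lose logarithmic factors [NPW] or reach (1) only for $s$ up to about $\sqrt n$ [AL, AR].

The same barrier appears in dimension reduction. Embeddings of $N$ points into dimension $O(\varepsilon^{-2}\log N)$, in time $O(n\log n)$ per point, were known for $\log N$ up to about $\sqrt n$ [AC, AL, JPSSS, Ch]. Beyond that range, logarithmic factors were lost [KW]. Yang [Y] treats two-round Hadamard embeddings of one fixed subspace. For a general set of Gaussian width $w$, Hadamard embeddings were known to reach dimension $\varepsilon^{-2}w^2$ up to logarithmic factors [ORS, SX]. Sun and Xu ask whether these factors can be removed [SX, Question I].

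### New results

Throughout, $\Omega$ contains each element of $[n]$ independently with probability $m/n\le1$, independently of all other randomness. We write $D_x$ for the diagonal matrix with diagonal $x$. A random vector $\zeta\in\mathbb R^n$ is *$K$-subgaussian* if $\mathbb Ee^{\langle\zeta,x\rangle}\le e^{K^2\|x\|_2^2/2}$ for all $x$. For complex vectors we identify $\mathbb C^n$ with $\mathbb R^{2n}$. The exponent $a\ge1$ is arbitrary and fixed.

**Theorem 1.** Let $U,W$ be $n\times n$ unitary matrices with entries of modulus at most $\beta/\sqrt n$. Let $\zeta$ be $K$-subgaussian with $|\zeta_j|=1$ for all $j$, for example a vector of independent random signs or uniform phases. There is $C=C(a,\beta,K)$ such that, for all $1\le s\le n$ and $0<\varepsilon<1$, condition (1) implies that
$$\sqrt{n/m}\,P_\Omega UD_\zeta W$$
has the $(s,\varepsilon)$-RIP with probability at least $1-n^{-a}$.

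If $W=U^*$ is the Fourier matrix, this is the random convolution of [Ro]. Taking $U=W=H$, the orthogonal Walsh–Hadamard matrix, shows that $P_\Omega HD_\zeta H$ achieves (1) at every sparsity, although $P_\Omega H$ does not.

**Theorem 2.** Let $\xi\in\mathbb R^n$ have independent, mean zero, variance one, $K$-subgaussian entries. There are $c,C>0$, depending only on $a$ and $K$, with the following property. If $0<\varepsilon<1$, $s\le c\varepsilon^2n/\log^4n$ and (1) holds, then
$$v\mapsto m^{-1/2}P_\Omega(\xi*v)$$
has the $(s,\varepsilon)$-RIP with probability at least $1-n^{-a}$.

This answers the question of [MRW] in their whole range of sparsities, and it gives the RIP in place of the null space property. Our failure probability is polynomially small, which is weaker than theirs. We make no claim about deterministic $\Omega$.

For $X\subset\mathbb R^n$ put $w(X)=\mathbb E\sup_{x\in X}\langle g,x\rangle$. Here and below $g$ is a standard Gaussian vector.

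**Theorem 3.** Let $2\le m\le n$ be powers of two. There is a random $m\times n$ matrix $\Phi$, generated from $O(n)$ random bits and applicable in $O(n\log n)$ operations, and an event $\mathcal E$ of probability at least $1-m^{-a}$, with the following property. For every $X\subset S^{n-1}$, $0<\varepsilon<1$ and $u\ge1$ with $m\ge C_a\varepsilon^{-2}(w(X)^2+u)$,
$$\mathbb P\Big\{\sup_{x\in X}\big|\|\Phi x\|_2^2-1\big|>\varepsilon\ \Big|\ \mathcal E\Big\}\le e^{-u}.$$
Up to scaling, $\Phi$ is a product of Walsh–Hadamard matrices, sign diagonals and coordinate restrictions.

In particular, $\Phi$ embeds any $N$ points in dimension $O(\varepsilon^{-2}\log N)$. The theorem also answers the question of Sun and Xu, using Hadamard transforms of geometrically decreasing sizes. Its proof gives a Kashin splitting with $O(n\log n)$ multiplication (Corollary 13).

### Outline

Normalize the convolution of a sparse unit vector so that its typical coordinate has size one. Coordinates below $C\sqrt{\log(en/s)}$ can be handled by a union bound, once their empirical distribution is known to be subgaussian. The difficulty lies in the larger coordinates, which we call peaks.

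Section 3 proves a Gaussian multiplier inequality. Section 4 uses it to show that, apart from components of very small entropy, the distribution is subgaussian and the peaks have energy $O(s\log^4(en/s))$. Section 5 shows that random sampling removes the surplus logarithms. To do so it encodes the positions of the peaks by the mistakes of an online predictor. Section 6 combines these estimates, and Section 7 proves Theorem 3.

Charging the mistakes at all amplitudes to one potential is the idea of [BIK]. Their potential needs bounded entries, so we construct a different one. Cancelling a logarithm of entropy against a Poisson tail goes back to the proofs of the $\Lambda(p)$ theorem by Bourgain and Talagrand (see [Ta]).

## 2. The core estimate

Let $B_p$ be the unit ball of $\ell_p^n$, and let $\Sigma_k$ be the set of $k$-sparse vectors in $B_2$. Put $\|x\|_{[k]}=\sup_{y\in\Sigma_k}\langle x,y\rangle$, the Euclidean norm of the $k$ coordinates of $x$ largest in modulus. Call a real $n\times n$ matrix *flat* if its operator norm is at most $1$ and its entries have modulus at most $n^{-1/2}$. Set
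$$R=en/s,\qquad L=\log R,\qquad d=sL,\qquad \delta=m/n,\qquad \delta_i=\mathbf 1_{i\in\Omega},\qquad\eta_i=\delta_i-\delta.$$
Note that $L\ge1$ and $\log(en)\le d\le n$.

**Theorem 4.** Let $U,W$ be flat, let $\zeta\in\mathbb R^n$ be $1$-subgaussian, and put $A=\sqrt n\,UD_\zeta W$. Suppose $d\le m\le n$. With probability at least $1-n^{-a}$, the condition
$$\|\zeta\|_\infty\le R\quad\text{and}\quad\sup_{v\in\Sigma_s}\|Av\|_2\le\sqrt n\tag{H}$$
implies
$$\sup_{v\in\Sigma_s}\Big|\sum_i\eta_i(Av)_i^2\Big|\le C_a\sqrt{dm}.$$

**Proof of Theorems 1 and 2 from Theorem 4.** Let subscripts $1,2$ denote real and imaginary parts, and put $y=Wv$. Then
$$\operatorname{Re}(UD_\zeta Wv)=[\,U_1,-U_1,-U_2,-U_2\,]\;D_{(\zeta_1,\zeta_2,\zeta_1,\zeta_2)}\;(y_1,y_2,y_2,y_1).$$
The last vector is a real linear function of the $2s$-sparse vector $(v_1,v_2)$. Pad the matrices with zeros to size $4n$, and divide the three factors by constants depending on $a,\beta,K$. This gives the setting of Theorem 4 with parameters $(4n,2s,4m)$. For the imaginary part, replace $U$ by $-iU$. Hence the conclusion of Theorem 4 holds for $\sum_i\eta_i|(Av)_i|^2$ in the complex setting, provided (H) holds up to constant factors at sparsity $2s$.

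In Theorem 1 we have $\|\zeta\|_\infty=1$ and $\|Av\|_2^2=n\|v\|_2^2$. Dividing the conclusion by $m$ proves the theorem.

In Theorem 2, $\xi*v=\sqrt n\,\mathcal F^*D_\zeta\mathcal Fv$, where $\mathcal F$ is the unitary Fourier matrix and $\zeta=\mathcal F\xi$. A union bound gives $\|\zeta\|_\infty\le C\sqrt{\log n}\le CR$. By [KMR, Theorem 4.1] with all rows kept, $v\mapsto n^{-1/2}\xi*v$ has the $(2s,\varepsilon/2)$-RIP with probability at least $1-p$ when
$$n\ge C\varepsilon^{-2}s\max\{\log^2(2s)\log^2n,\ \log(1/p)\}.$$
This supplies (H) up to constants. Theorem 4 then bounds the difference between $m^{-1}\|P_\Omega(\xi*v)\|_2^2$ and $n^{-1}\|\xi*v\|_2^2$ by $\varepsilon/2$ on $s$-sparse unit vectors. Applying these statements with a larger exponent $a$ gives the stated probability. ∎

**Conventions.** In Sections 3–6, constants depend only on $a$, and $x\lesssim y$ means $x\le Cy$. "With high probability" (whp) means with probability $1-O(n^{-a-1})$. We may assume that $n$ is large, since under (H) the supremum in Theorem 4 is at most $n$.

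We use Gaussian concentration, the Sudakov–Fernique inequality, symmetrization and contraction, together with the following two facts.

**(T1)** If $\zeta$ is $1$-subgaussian, $p$ is a seminorm with $p\le\ell\|\cdot\|_2$, and $u\ge1$, then
$$\mathbb P\{p(\zeta)>C(\mathbb Ep(g)+\ell\sqrt u)\}\le e^{-u}.$$
This is the subgaussian comparison that follows from the majorizing measure theorem [Ve, §§8.5–8.6].

**(T2)** If $F$ is convex and $\ell$-Lipschitz, then $\mathbb P\{F(\eta)>\mathbb EF(\eta)+\ell\sqrt{2u}\}\le e^{-u}$ [BLM, Theorem 6.10].

## 3. A Gaussian multiplier inequality

For finite $Z\subset\mathbb R^n$, let $\mathcal N(Z,\lambda)$ be the least number of translates of $\lambda B_\infty$ that cover $Z$. Define
$$\mathcal D(Z)=\int_0^\infty\sqrt{\log\mathcal N(Z,\lambda)}\,d\lambda,\qquad\Gamma(Z)=\mathcal D(Z)+\sqrt{\log n}\,\max_{z\in Z}\|z\|_\infty.$$
Neither quantity increases on passing to a subset.

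**Lemma 5.** If $V$ is flat, $Z\subset\rho\sqrt nB_2$ is finite and $1\le k\le n$, then
$$\mathbb E\max_{z\in Z}\|VD_gz\|_{[k]}\lesssim\rho\sqrt{k\log(en/k)}+\mathcal D(Z).$$

Ordinary chaining would incur a term of the first kind at every scale. Here it occurs only once.

**Proof.** *Step 1: digits.* Put $\lambda_j=2^{-j}$ and $N_j=\mathcal N(Z,\lambda_j)$ for $j\in\mathbb Z$. Assign to each $z$ the centre of a cube containing it in an optimal cover at scale $\lambda_j$. Replace by zero the coordinates of this centre that have modulus at most $2\lambda_j$, and round the others to a nearest multiple of $\lambda_j$. Call the result $\pi_jz$.

The map $\pi_j$ takes at most $N_j$ values, and $\|z-\pi_jz\|_\infty\le3\lambda_j$. Also $(\pi_jz)_i=0$ whenever $|z_i|\le\lambda_j$. Choose $j_0$ with $\pi_{j_0}\equiv0$, and put $\Delta_jz=\pi_jz-\pi_{j-1}z$. Its entries lie in $\lambda_j\{-9,\dots,9\}$ and vanish where $|z_i|\le\lambda_j$. Hence
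$$\sum_j\|\Delta_jz\|_2^2\le108\|z\|_2^2\le n\nu,\qquad\nu:=108\rho^2.$$
Below, indices run over $j_0<j\le J$. It suffices to prove the bound for $\pi_Jz$ in place of $z$, uniformly in $J$.

*Step 2: making the scales independent.* Fix $z,z'\in Z$, vectors $y,y'$ and a coordinate $i$. Put
$$b_j=(\Delta_jz)_iy_i-(\Delta_jz')_iy'_i.$$
Group the indices $j$ according to the pair of digits $\lambda_j^{-1}((\Delta_jz)_i,(\Delta_jz')_i)$. There are at most $19^2$ groups. Within a group, $b_j$ is a fixed multiple of $2^{-j}$, so the square of the sum is at most four times the sum of the squares. Therefore $(\sum_jb_j)^2\le38^2\sum_jb_j^2$.

Use this with $y=V^\top x$ and $y'=V^\top x'$, where $x,x'\in\Sigma_k$. The Sudakov–Fernique inequality gives
$$\mathbb E\max_z\|VD_g\pi_Jz\|_{[k]}\le38\,\mathbb E\max_z\|S_J(z)\|_{[k]},\qquad S_j(z)=\sum_{l\le j}VD_{g^l}\Delta_lz,$$
where the $g^l$ are independent standard Gaussian vectors.

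*Step 3: a supermartingale.* Put $\tau=\sqrt{2\nu\log(en/k)}$. With $\gamma$ a standard normal variable, define
$$F_t(y)=\Big(\sum_i\mathbb E\big(|y_i+\sqrt t\,\gamma|-\tau\big)_+^2\Big)^{1/2}.$$
This function is $1$-Lipschitz in $y$. By convexity, each summand is nondecreasing in $t$. Also
$$\|y\|_{[k]}\le\tau\sqrt k+F_t(y),\qquad F_\nu(0)^2\le n\nu e^{-\tau^2/2\nu}\le\nu k.$$
Set $t_j(z)=\nu-n^{-1}\sum_{l\le j}\|\Delta_lz\|_2^2\ge0$ and $Y_j(z)=F_{t_j(z)}(S_j(z))$, so that $Y_{j_0}=F_\nu(0)$.

By flatness, each coordinate of $VD_{g^j}\Delta_jz$ is a centred Gaussian variable of variance at most $t_{j-1}-t_j$. Since $F_t^2$ is a sum over coordinates, $\mathbb E_{g^j}Y_j(z)^2\le Y_{j-1}(z)^2$. Thus $\mathbb E_{g^j}Y_j(z)\le Y_{j-1}(z)$.

Moreover, $Y_j(z)-Y_{j-1}(z)$ is $9\lambda_j$-Lipschitz in $g^j$, and it depends on $z$ only through $(\pi_lz)_{l\le j}$. Gaussian concentration gives
$$\mathbb E\max_z\big(Y_j(z)-Y_{j-1}(z)\big)\le9\lambda_j\Big(2\sum_{l\le j}\log N_l\Big)^{1/2}.$$
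The sum of these bounds is $O(\sum_l\lambda_l\sqrt{\log N_l})=O(\mathcal D(Z))$. Hence
$$\mathbb E\max_z\|S_J(z)\|_{[k]}\le\tau\sqrt k+\sqrt{\nu k}+C\mathcal D(Z).\qquad∎$$

By (T1) and a union bound over $k$, under the same hypotheses we have whp
$$\max_{z\in Z}\|VD_\zeta z\|_{[k]}\lesssim\rho\sqrt{k\log(en/k)}+\Gamma(Z)\qquad\text{for all }k.\tag{2}$$

The next lemma is Maurey's empirical method with clipped increments. Its bound does not depend on $n$.

**Lemma 6.** Let $V$ be flat and $M\ge2$. There is a finite set $Z$ with $\Gamma(Z)\lesssim\log^2M$ such that
$$V(\sqrt nB_1)\cap\big(Mn^{-1/2}B_\infty+M^{-1}B_2\big)\subset Z+CM^{-1}B_2.$$

**Proof.** Let $N_0$ and $N_1$ be the least elements of $\{1,2,4,\dots\}$ that are at least $n/M^2$ and $nM^2$, respectively. Let $N$ range over the $O(\log M)$ powers of two from $N_0$ to $N_1$. Put $\lambda_N=12\sqrt{(\log M)/N}$.

A point $z$ of the left side is the mean of a random vector with values in $\{0\}\cup\{\pm\sqrt nVe_l\}_l\subset B_\infty$. Let $z_N$ be an average of $N$ independent copies. Over all $z$, it has at most $\binom{2n+N}N\le e^{CN\log M}$ possible values. We have $\mathbb E\|z-z_{N_1}\|_2\le1/M$. With distances in $\ell_2$, Hoeffding's inequality in each coordinate gives
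$$\mathbb E\operatorname{dist}\big(z_N-z,\tfrac13\lambda_NB_\infty\big)^2\le\frac{4n}Ne^{-N\lambda_N^2/18}\le M^{-4}.$$
Also $\operatorname{dist}(z,2N_0^{-1/2}B_\infty)\le1/M$. If $N_0=1$, this holds because $z\in B_\infty$. Otherwise it holds because $N_0<2n/M^2$.

Put $y_{N_0}=z_{N_0}$ and $y_N=z_N-z_{N/2}$ for $N>N_0$. Let $\bar y_N$ be the nearest point to $y_N$ in $\lambda_NB_\infty$. The preceding estimates give
$$\mathbb E\Big\|z-\sum_N\bar y_N\Big\|_2\lesssim M^{-1}+M^{-2}\log M\lesssim M^{-1}.$$
So the inclusion holds for $Z=\sum_NZ_N$, where $Z_N$ is the set of all possible values of $\bar y_N$.

Since $\log|Z_N|\lesssim N\log M$ and $Z_N\subset\lambda_NB_\infty$, we have
$$Z\subset4\lambda_{N_0}B_\infty,\qquad\log\mathcal N(Z,3\lambda_N)\lesssim N\log M,\qquad\log|Z|\lesssim N_1\log M.$$
Thus $\mathcal D(Z)\lesssim\sum_N\lambda_N\sqrt{N\log M}\lesssim\log^2M$. Finally, $\log n\le\log(M^2N_0)\lesssim N_0\log M$, so $\lambda_{N_0}\sqrt{\log n}\lesssim\log M$. ∎

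## 4. The shape of $Av$

In Sections 4–6 we work in the setting of Theorem 4. Put $M=R^{50}$. Call $v\in\Sigma_s-\Sigma_s$ *regular* if
$$\sqrt{n/s}\,Wv\in Mn^{-1/2}B_\infty+M^{-1}B_2.$$

**Proposition 7.** There is a constant $\kappa>0$ such that whp (H) implies the following. For every regular $v$, the vector $f=Av$ satisfies
$$\sum_{i:\,|f_i|>\lambda}f_i^2\lesssim ne^{-\kappa\lambda^2}+sL^4\qquad\text{for all }\lambda\ge0.\tag{3}$$

**Proof.** Put $z=\frac12\sqrt{n/s}\,Wv$. Then $z\in W(\sqrt nB_1)$, $\|z\|_2\le\sqrt{n/s}$ and $f=2\sqrt s\,UD_\zeta z$. Lemma 6 gives $z=z'+z''$ with $z'\in Z\cap C\sqrt{n/s}\,B_2$ and $\|z''\|_2\lesssim1/M$. Apply (2) to this subset of $Z$, with $\rho=C/\sqrt s$, and use $\|\zeta\|_\infty\le R$ for $z''$. We obtain
$$\|f\|_{[k]}^2\le C_1\max\{k\log(en/k),\,sL^4\}\qquad\text{for all }k.$$

Let $k$ be the number of coordinates with $|f_i|>\lambda$, and assume $k\ge1$. The left side of (3) equals $\|f\|_{[k]}^2$ and is at least $k\lambda^2$. If the maximum is $sL^4$, we are done. Otherwise $k\le en\,e^{-\lambda^2/C_1}$, and so
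$$k\log(en/k)\le\sqrt{enk}\le en\,e^{-\lambda^2/2C_1}.\qquad∎$$

We distinguish the *sparse case* $R>n^{1/100}$ from the *dense case* $R\le n^{1/100}$. In the sparse case every $v\in\Sigma_s$ is regular, because $\|\sqrt{n/s}\,Wv\|_\infty\le1\le M/\sqrt n$.

The rest of this section concerns only the dense case. Let $T$ range over the numbers $R,2R,4R,\dots$ not exceeding $2n^{1/8}$. Define
$$\mathcal L_T=nT^{-4}B_1\cap\sqrt n\,T^6B_2,\qquad\mathcal P=\bigcap_T\,(TB_\infty+U\mathcal L_T).$$

**Proposition 8.** In the dense case, whp (H) implies $A\Sigma_s\subset C_2(\sqrt dB_2+\mathcal P)$ for a constant $C_2\ge1$.

**Proof.** By separation of convex sets, it suffices to show that $\|A^\top u\|_{[s]}\lesssim1$ whenever $\|u\|_2\le d^{-1/2}$ and $u$ lies in the polar $\mathcal P^\circ$.

The polar of the intersection is the convex hull of the polars. So $u=\sum_Tu_T$, where
$$\|u_T\|_1\le1/T,\qquad U^\top u_T\in\mathcal L_T^\circ\subset T^4n^{-1}B_\infty+T^{-6}n^{-1/2}B_2.$$
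Lemma 6, for the matrix $U^\top$ and the parameter $T^5$, applies to $\sqrt n\,TU^\top u_T$. Let $Z^{(T)}$ be the set it provides. Then
$$z:=\sqrt n\,U^\top u\in Z+CR^{-6}B_2,\qquad Z:=\sum_TT^{-1}Z^{(T)}.$$
To cover $Z$ at radius $\lambda$, cover the summand indexed by $T$ at radius $\lambda/(4\sqrt T)$. This gives
$$\Gamma(Z)\lesssim\sum_TT^{-1/2}\log^2T\lesssim1.$$

Since $\|z\|_2\le\sqrt{n/d}$ and $d\le n$, we may replace $Z$ by $Z\cap C\sqrt{n/d}\,B_2$. Now $A^\top u=W^\top D_\zeta z$. Apply (2) with $k=s$ and $\rho=C/\sqrt d$, and use $\|\zeta\|_\infty\le R$ for the remainder. ∎

Put $t_0=2C_2R^2$ and $\psi(x)=(|x|-t_0)_+^2$.

**Proposition 9.** In the dense case, fix $A$ satisfying (H) and the inclusion in Proposition 8. Then whp over $\Omega$,
$$\sup_{v\in\Sigma_s}\Big|\sum_i\eta_i\psi((Av)_i)\Big|\lesssim\sqrt{dm}.$$

**Proof.** Let $\mathcal P'=C_2\mathcal P\cap2C_2\sqrt nB_2$. Every $Av$ is within Euclidean distance $C_2\sqrt d$ of some $p\in\mathcal P'$. The largest scale $T_*$ is at least $n^{1/8}$, so flatness of $U$ gives
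$$\|p\|_\infty\le C_2(T_*+\sqrt n\,T_*^{-4})\le2C_2T_*\lesssim n^{1/8}\qquad(p\in\mathcal P').$$
Define
$$\psi_T(x)=\psi(\min\{|x|,8C_2T^2\})-\psi(\min\{|x|,2C_2T^2\}).$$
Then $\psi(p_i)=\sum_T\psi_T(p_i)$. The function $\psi_T$ is $O(T^2)$-Lipschitz and vanishes for $|x|\le2C_2T^2$.

For each $T$ choose $q\in C_2U\mathcal L_T$ with $\|p-q\|_\infty\le C_2T$. The numbers $\psi_T(p_i)$ and $\psi_T(q_i)$ can differ only if $|p_i|>C_2T^2$, which holds for $O(n/T^4)$ indices. Hence
$$\sum_i|\psi_T(p_i)-\psi_T(q_i)|\lesssim n/T.$$
Let $\sigma$ be a vector of independent random signs. Symmetrization and contraction give
$$\mathbb E\sup_{q\in C_2U\mathcal L_T}\Big|\sum_i\eta_i\psi_T(q_i)\Big|\lesssim T^2\,\mathbb E\sup_{b\in\mathcal L_T}\langle U^\top\sigma,b\rangle\lesssim T^2\big(nT^{-4}\tau+nT^6e^{-\tau^2/4}\big).$$
In the last step we clipped the $1$-subgaussian coordinates of $U^\top\sigma$ at height $\tau$. We used the $\ell_1$ bound on $b$ for the clipped part and the $\ell_2$ bound for the excess. With $\tau^2=40\log T$, the right side is $O(n/T)$.

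Summing over $T$, the function $F(\eta)=\sup_{p\in\mathcal P'}|\sum_i\eta_i\psi(p_i)|$ has mean $O(n/R)=O(s)$. It is convex, with Lipschitz constant at most $\sup\|p\|_\infty\|p\|_2\lesssim n^{5/8}$. Since $s\ge n^{99/100}$, (T2) gives $F(\eta)\lesssim s$ whp. On this event, both $\sum_i\delta_i\psi(p_i)$ and $\sum_i\delta\psi(p_i)$ are $O(m)$ for all $p\in\mathcal P'$.

Finally, $\sqrt\psi$ is $1$-Lipschitz. Replacing $p$ by $Av$ therefore changes the square root of each of these two sums by $O(\sqrt d)$. The sums themselves change by $O(\sqrt{dm})$. ∎

## 5. Sampling the peaks

Let $N_*=n$ if $s\ge L$, and $N_*=s$ otherwise. For $I\subset[n]$ put $E_l(I)=\sum_{i\in I}A_{il}^2$.

**Lemma 10.** There is a constant $C_3$ such that whp, for all $I$ with $|I|\le N_*$,
$$\sum_{l:\ E_l(I)>C_3(|I|+L)}E_l(I)\le C_3|I|d.\tag{4}$$

**Proof.** First let $1\le|I|=k\le s$, and let $A_I$ be the submatrix with rows in $I$. Let $\|\cdot\|_*$ be the norm whose unit ball consists of the matrices $X'+X''$ such that $\|X'\|_F\le\sqrt{kd}$ and every column of $X''$ has Euclidean norm at most $\sqrt k+\sqrt{2L}$.

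Suppose for a moment that $\zeta=g$. By flatness, $\sqrt{E_l(I)}$ is a $1$-Lipschitz function of $g$ with mean at most $\sqrt k$. Thus
$$\mathbb E\sum_l\big(\sqrt{E_l(I)}-\sqrt k-\sqrt{2L}\big)_+^2\le2ne^{-L}\le s,$$
and so $\mathbb E\|A_I\|_*\le2$.

For any $\zeta$, each row of $A$ has norm at most $\|\zeta\|_2$. Hence $\|A_I\|_*\le\|\zeta\|_2/\sqrt d$. There are at most $e^d$ sets of size at most $s$, so we may apply (T1) with $u=(a+2)d$ to all of them. Whp each has a decomposition $A_I=X'+X''$ with
$$\|X'\|_F^2\le Ckd,\qquad\max_l\|X''e_l\|_2^2\le C(k+L).$$

If $k>s\ge L$, split $I$ into at most $2k/s$ sets of size at most $s$, and stack their decompositions. The same bounds then hold with $3C$ in place of $C$. Finally, $E_l(I)>12C(k+L)$ implies $E_l(I)\le4\|X'e_l\|_2^2$. This proves (4). ∎

Taking $|I|=1$ in (4) gives
$$\|Av\|_\infty\lesssim\sqrt d\qquad(v\in\Sigma_s-\Sigma_s).\tag{5}$$

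A *history* is a sequence $h=(i_t,\lambda_t,\sigma_t)_{t=1}^N$ with $N\le N_*$, distinct rows $i_t$, weights $\lambda_1\ge\dots\ge\lambda_N>0$, and signs $\sigma_t$. Put $Q(h)=\sum_t\lambda_t^2$.

**Lemma 11.** Suppose $A$ satisfies (4). There is a real function $\Psi$ on histories with $\Psi(\emptyset)=0$ and the following properties.

1. If $h_+$ and $h_-$ extend $h$ by $(i,\lambda,+1)$ and $(i,\lambda,-1)$, then $\Psi(h_+)+\Psi(h_-)=2\Psi(h)$.
2. For a constant $C_4$, every history $h$ and every $v\in\Sigma_s-\Sigma_s$,
$$\sum_t\sigma_t\lambda_t(Av)_{i_t}\le\Psi(h)+\tfrac18Q(h)+C_4d.$$

**Proof.** Write $Q=Q(h)$. Call the pair $(t,l)$ *light* if $\sum_{t'\le t}A_{i_{t'}l}^2\le2C_3(t+L)$, and *heavy* otherwise. Split row $i_t$ of $A$ as $a_t+b_t$, its light and heavy entries. This splitting depends only on $i_1,\dots,i_t$.

*Heavy entries.* Let $k\le N$ be a power of two, and apply (4) to $I=\{i_t:t<2k\}$. A heavy pair with $k\le t<2k$ has $E_l(I)>C_3(|I|+L)$. Therefore $\sum_{k\le t<2k}\|b_t\|_2^2\le2C_3kd$. Monotonicity of the weights gives $\sum_kk\lambda_k^2\le2Q$, where $k$ runs over powers of two. Hence
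$$\sum_t\lambda_t^2\|b_t\|_2^2\le4C_3dQ.\tag{6}$$

*Light entries.* By considering the last light time up to $t$, we see that $\sum_{t'\le t}a_{t'l}^2\le2C_3(t+L)$ for all $t,l$. Cauchy–Schwarz and summation by parts give, respectively,
$$\sum_{t\le L}\lambda_t|a_{tl}|\le2\sqrt{C_3LQ},\qquad\sum_{t>L}\lambda_t^2a_{tl}^2\le4C_3Q.$$
Put $\alpha=1/(128C_3)$ and $\theta=\alpha/\sqrt s$. Since $\log\cosh x\le\min\{|x|,x^2/2\}$,
$$c_l:=\sum_t\log\cosh(\theta\lambda_ta_{tl})\le2\theta\sqrt{C_3LQ}+2C_3\theta^2Q.\tag{7}$$

*The potential.* Put $y=\sum_t\sigma_t\lambda_ta_t$, $z=\sum_t\sigma_t\lambda_tb_t$ and $G_l=e^{-c_l}\cosh(\theta y_l)$. Define $\Psi=\Psi_1+\Psi_2$ by
$$\Psi_1=\frac s\alpha\Big(\frac1n\sum_lG_l-1\Big),\qquad\Psi_2=\frac\alpha d\Big(\|z\|_2^2-\sum_t\lambda_t^2\|b_t\|_2^2\Big).$$
Property 1 follows from the addition formula for $\cosh$ and the parallelogram law.

For property 2, the left side equals $\langle y+z,v\rangle$. Put $w_l=|v_l|/\sqrt s$, so that $\sum w_l\le2$ and $s\sum w_l^2\le4$. Using $\log x\le x$ twice,
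$$w_l\log(2G_l)\le w_l\log(2nw_l)+G_l/n\le w_l(L+sw_l)+G_l/n.$$
Since $\theta|y_l|\le c_l+\log(2G_l)$, estimate (7) gives
$$\langle y,v\rangle\le\frac s\alpha\Big(2\max_lc_l+6L+\frac1n\sum_lG_l\Big)\le\Psi_1+4\sqrt{C_3dQ}+4C_3\alpha Q+\frac{7d}\alpha.$$
By (6),
$$\langle z,v\rangle\le2\|z\|_2\le\frac\alpha d\|z\|_2^2+\frac d\alpha\le\Psi_2+4C_3\alpha Q+\frac d\alpha.$$
Add the two bounds, using $8C_3\alpha=1/16$ and $4\sqrt{C_3dQ}\le Q/16+64C_3d$. ∎

Suppose $s\ge L$ and $u\in\mathbb R^n$. Use the nonzero $|u_i|$, in decreasing order, as weights, and choose the signs independently at random. Property 1 gives $\mathbb E\Psi=0$. Property 2, after rescaling $u$ to have norm $\sqrt d$, then gives
$$\mathbb E_\sigma\sup_{v\in\Sigma_s-\Sigma_s}\sum_i\sigma_iu_i(Av)_i\lesssim\sqrt d\,\|u\|_2.\tag{8}$$

Fix $\lambda_0=C_0\sqrt L$ with $C_0^2>\max\{1,8C_4,4/\kappa\}$. Then (3) gives
$$\sum_{i:\,|f_i|>\lambda_0/2}f_i^2\lesssim sL^4\qquad(f=Av,\ v\text{ regular}).\tag{9}$$

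**Proposition 12.** Fix $A$ satisfying (4) and (9). Let $\lambda_*\ge1$ satisfy
$$\log\lambda_*\lesssim L,\qquad\lambda_*^2\log n\lesssim dL.\tag{10}$$
Then whp over $\Omega$, every $f=Av$ with $v$ regular satisfies
$$\sum_{i\in\Omega:\ \lambda_0<|f_i|\le\lambda_*}f_i^2\lesssim\sqrt{dm}.$$

**Proof.** If $\delta\ge R^{-1/2}$, then $\sqrt{dm}\gtrsim sR^{1/4}\gtrsim sL^4$, and (9) suffices. So assume $\delta<R^{-1/2}$. Let $\lambda$ range over the numbers $2^j\lambda_0\le\lambda_*$ with $j\ge0$. There are $J\lesssim L$ of these scales.

*Encoding.* Given $f$, start with the empty history and treat the scales in decreasing order. At scale $\lambda$, make one pass, in increasing order, through the rows not yet in the history. At row $i$, let $h_\pm$ extend the current history $h$ by $(i,\lambda,\pm1)$, and predict the value
$$p=\frac{\Psi(h_+)-\Psi(h_-)}{2\lambda}.$$
This is the prediction rule associated with a potential in online learning, which goes back to Cover. If $|f_i-p|>\lambda/4$, append $(i,\lambda,\sigma)$ with $\sigma=\operatorname{sign}(f_i-p)$. Otherwise leave $h$ unchanged.

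By property 1, appending an entry changes $\Psi$ by $\sigma\lambda p\le\sigma\lambda f_i-\lambda^2/4$. Summing and using property 2 gives
$$Q(h)\le8C_4d$$
at every stage. The length of $h$ is therefore at most $8C_4d/\lambda_0^2<s$. By induction, all the extensions used above have length at most $s\le N_*$, so the procedure is well defined.

Let $h_\lambda$ be the history after the pass at scale $\lambda$, and let $N_\lambda$ be its length. Let $\mathcal C_\lambda$ be the set of rows that were visited in this pass, were not appended, and had $|p|>3\lambda/4$. Every row with $|f_i|>\lambda$ occurs in $h_\lambda$ or in $\mathcal C_\lambda$. Every row in $\mathcal C_\lambda$ has $|f_i|>\lambda/2$. Summing geometric series and using (9),
$$\sum_\lambda\lambda^2N_\lambda\lesssim d,\qquad\sum_\lambda\lambda^2|\mathcal C_\lambda|\lesssim sL^4.\tag{11}$$

*Counting.* The order of the visits is fixed. So the unordered set of entries of $h_\lambda$ allows us to replay the procedure up to the end of pass $\lambda$ without knowing $f$, and it determines $\mathcal C_\lambda$. For given $\lambda$ and $N_\lambda=N$, the number of possibilities is at most
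$$\binom{2nJ}N\le e^{s/\lambda^3}\Big(\frac{2nJ\lambda^3}s\Big)^N\le\exp\big(s/\lambda^3+CLN\big).$$
Here we used $1/N!\le e^yy^{-N}$ with $y=s/\lambda^3$, and then (10). None of these sets depends on $\Omega$.

*Sampling.* For a fixed set $\mathcal C$,
$$\mathbb E\exp\big(\tfrac L4|\Omega\cap\mathcal C|\big)\le\exp(\delta R^{1/4}|\mathcal C|)\le\exp(R^{-1/4}|\mathcal C|).$$
Apply Markov's inequality and a union bound over $\lambda$, $N$ and the sets just counted. Whp, for all $f$ and $\lambda$,
$$L\,|\Omega\cap\mathcal C_\lambda|\lesssim R^{-1/4}|\mathcal C_\lambda|+s/\lambda^3+LN_\lambda+\log n.$$
By (10) and (11), the sum in the proposition is at most
$$4\sum_\lambda\lambda^2\big(N_\lambda+|\Omega\cap\mathcal C_\lambda|\big)\lesssim d+R^{-1/4}sL^3+s+\frac{\lambda_*^2\log n}L\lesssim d\le\sqrt{dm}.\qquad∎$$

## 6. Proof of Theorem 4

Fix $\zeta$ satisfying (H) and the conclusions of Proposition 7, Lemma 10 and, in the dense case, Proposition 8. All probabilities below refer to $\Omega$.

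Take a $1/4$-net in the unit sphere of each $s$-dimensional coordinate subspace, and let $\mathcal S$ be their union. We may arrange that $|\mathcal S|\le\binom ns9^s\le e^{4d}$. The supremum of the modulus of a quadratic form on $\Sigma_s$ is at most twice its maximum on $\mathcal S$. So it suffices to consider $v\in\mathcal S$.

**Step 1: reduction to regular vectors.** In the sparse case put $f=Av$, $\omega_i=f_i^2$ and $\lambda_*=C\sqrt d$, where $C$ is chosen so that $\|f\|_\infty\le\lambda_*$ by (5). Condition (10) holds because $\log n\lesssim L$. Proceed to Step 2.

In the dense case, let $b(v)$ be the vector obtained from $\sqrt nWv$ by keeping only the entries of modulus greater than $R^5$. It has at most $n/R^{10}$ nonzero entries and norm at most $\sqrt n$. By the volumetric bound, such vectors can be partitioned into $\exp(O(nL/R^{10}))$ cells of diameter at most $\sqrt s/M$. For each cell that meets $b(\Sigma_s)$, choose one preimage in $\Sigma_s$. This gives a set $\mathcal V\subset\Sigma_s$ with $\log|\mathcal V|\lesssim n/R^9$.

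Let $v^0\in\mathcal V$ be the representative of $v$. Then
$$\sqrt nW(v-v^0)\in2R^5B_\infty+(\sqrt s/M)B_2,$$
so $v-v^0$ is regular.

Put $y=Av^0$, $f=A(v-v^0)$ and $\phi(x)=x^2-\psi(x)$. The derivative $\phi'$ is nondecreasing, $2$-Lipschitz and bounded in modulus by $2t_0$. Hence
$$(Av)_i^2=\psi((Av)_i)+\phi(y_i)+\phi'(y_i)f_i+\omega_i,\qquad0\le\omega_i\le\min\{f_i^2,\,4t_0|f_i|\}.\tag{12}$$
Proposition 9 handles the first term. The contribution of the second and third terms is at most
$$F_{v^0}(\eta)=\Big|\sum_i\eta_i\phi(y_i)\Big|+\sup_{w\in\Sigma_s-\Sigma_s}\sum_i\eta_i\phi'(y_i)(Aw)_i.$$
By (H), this convex function is $O(t_0\sqrt n)$-Lipschitz. Its first term has mean $O(t_0\sqrt n)=O(s)$. Since $s\ge L$ in the dense case, symmetrization and (8) bound the mean of its second term by
$$C\sqrt d\ \mathbb E\Big(\sum_i\delta_iy_i^2\Big)^{1/2}\lesssim\sqrt{dm}.$$
Apply (T2) with $u=\log|\mathcal V|+(a+1)\log n\lesssim n/R^9$. The deviation is $O(nR^{-5/2})=O(s)$. Thus whp $F_{v^0}(\eta)\lesssim\sqrt{dm}$ for all $v^0\in\mathcal V$.

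In the dense case put $\lambda_*=Rt_0$. This is $O(R^3)$, so (10) holds.

In both cases it remains to bound $\sum_i\eta_i\omega_i$. Here $0\le\omega_i\le f_i^2$, the vector $f$ is the image of a regular vector, and $f$ and $\omega$ do not depend on $\Omega$.

**Step 2: coordinates with $|f_i|\le\lambda_0$.** Let $\theta_0=\min\{\kappa/4,1/(2C_0^2)\}$, so that $e^{\theta_0\lambda_0^2}\le\sqrt R$. Apply (3) to the shells $l<|f_i|\le\min\{l+1,\lambda_0\}$ for integers $l\ge0$. This gives
$$\sum_{|f_i|\le\lambda_0}f_i^4e^{\theta_0f_i^2}\lesssim n\sum_{l\ge0}(l+1)^2e^{\theta_0(l+1)^2-\kappa l^2}+sL^6\sqrt R\lesssim n.$$
For $Y=\sum_{|f_i|\le\lambda_0}\eta_i\omega_i$ and $|\theta|\le\theta_0$, it follows that
$$\log\mathbb Ee^{\theta Y}\le\delta\sum_{|f_i|\le\lambda_0}\big(e^{\theta\omega_i}-1-\theta\omega_i\big)\lesssim\theta^2m.$$
Taking $\theta=\pm\theta_0\sqrt{d/m}$ gives $\mathbb P\{|Y|>C\sqrt{dm}\}\le2e^{-(a+5)d}$ for a suitable $C$. A union bound shows that whp $|Y|\lesssim\sqrt{dm}$ for every $v\in\mathcal S$.

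**Step 3: coordinates with $|f_i|>\lambda_0$.** Use $|\eta_i|\le\delta+\delta_i$. By (9),
$$\delta\sum_{|f_i|>\lambda_0}\omega_i\lesssim\delta sL^4\lesssim s\sqrt{\delta R}\lesssim\sqrt{dm}.$$
Proposition 12 bounds the sum of $\delta_i\omega_i$ over $\lambda_0<|f_i|\le\lambda_*$. Coordinates with $|f_i|>\lambda_*$ occur only in the dense case. There (12) gives $\omega_i\le4f_i^2/R$, so by (9) they contribute $O(sL^4/R)=O(s)$.

All contributions are $O(\sqrt{dm})$. The total failure probability is $O(n^{-a-1})$, which is at most $n^{-a}$ for large $n$. ∎

## 7. Fast dimension reduction

In this section $n$ is a power of two.

**Corollary 13.** Let $D,D'$ be independent random sign diagonals, and put $G=HDHD'HDH$. With probability at least $1-n^{-a}$, for all $1\le k\le n$,
$$\text{every $k\times k$ submatrix of $G$ has operator norm at most }C\sqrt{k\log(en/k)/n}.\tag{13}$$
On this event, $\|x\|_1+\|Gx\|_1\ge c\sqrt n\,\|x\|_2$ for all $x\in\mathbb R^n$.

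**Proof.** Apply Theorem 4 with $A=\sqrt nHDH$, $m=n/2$, $D'=D_{2\eta}$ and exponent $a+1$. Condition (H) always holds, and $\langle Gv,v\rangle=\frac2n\sum_i\eta_i(Av)_i^2$. A union bound over $s$ gives $|\langle Gv,v\rangle|\lesssim\sqrt{d/n}$ on every $\Sigma_s$. For $d>n/2$ this bound is trivial. The matrix $G$ is symmetric, and each $k\times k$ submatrix lies in a principal submatrix of size at most $2k$. This proves (13).

For the last claim we may assume $n$ is large. Choose $k$ proportional to $n$ so that the bound in (13) is at most $1/2$. Let $\|x\|_2=1$ and $y=Gx$. Removing the $k$ largest coordinates of any vector $z$ leaves Euclidean norm at most $\|z\|_1/\sqrt k$. Hence
$$1=\langle Gx,y\rangle\le\tfrac12+(\|x\|_1+\|y\|_1)/\sqrt k.\qquad∎$$

Fix an orthogonal $G$ satisfying (13). Let $D''$ be a new random sign diagonal. Let $S$ keep one coordinate from each pair $\{2j-1,2j\}$, chosen uniformly and independently. Put
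$$\Theta_n=\sqrt2\,SGD'':\mathbb R^n\to\mathbb R^{n/2}.$$

**Lemma 14.** For every unit vector $x$ and every $u\ge1$,
$$\mathbb P\big\{\big|\|\Theta_nx\|_2^2-1\big|>C\sqrt{u/n}\big\}\le4e^{-u}.$$

**Proof.** Since $\|\Theta_nx\|_2^2\le2$, we may assume that $u\le n$ and that $u$ is an integer. Put $f=\sqrt nGD''x$.

Fix $k$ and put $\ell=\log(en/k)$. Write $x=x'+x''$, where $x'$ consists of the $k$ largest coordinates. By (13), $\|\sqrt nGD''x'\|_{[k]}\lesssim\sqrt{k\ell}$.

For $w\in\Sigma_k$, the vector $y=\sqrt nG^\top w$ has $\|y\|_{[k]}\lesssim\sqrt{k\ell}$. Its coordinates outside the $k$ largest are therefore $O(\sqrt\ell)$. Since $\|x''\|_\infty\le k^{-1/2}$ and $\|x''\|_2\le1$, we get $\sum_i(x''_iy_i)^2\lesssim\ell$. Apply Hoeffding's inequality to $\langle D''x'',y\rangle$, for $w$ in a $1/2$-net on each support. These nets have at most $e^{3k\ell}$ points in total. We obtain
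$$\|f\|_{[k]}\lesssim\sqrt k\,\log(en/k)$$
with probability at least $1-e^{-k}$.

With probability at least $1-2e^{-u}$ this holds for all $k\ge u$. Then the sum of squares of the $u$ largest coordinates of $f$ is $O(u\log^2(en/u))=O(\sqrt{un})$. The sum of fourth powers of the others is $O(\sum_k\log^4(en/k))=O(n)$. Finally,
$$n\big(\|\Theta_nx\|_2^2-1\big)=\sum_j\sigma_j(f_{2j-1}^2-f_{2j}^2),$$
where the signs $\sigma_j$ are independent of each other and of $f$. Bound the contribution of the $u$ largest coordinates in absolute value, and apply Hoeffding's inequality to the rest. ∎

**Proof of Theorem 3.** We halve the dimension repeatedly, a familiar device (see for example [J]). Put
$$\Phi=\Theta_{2m}\Theta_{4m}\cdots\Theta_n,$$
with independent randomness in each factor. The costs decrease geometrically, so $\Phi$ uses $O(n\log n)$ operations and $O(n)$ random bits.

Let $\mathcal E$ be the event that all the matrices $G$ in these factors satisfy (13). Its complement has probability at most $\sum_{j\ge1}(2^jm)^{-a}\le m^{-a}$. From now on these matrices are fixed and satisfy (13).

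*One vector.* We claim that for unit $x$ and $u\ge1$,
$$\mathbb P\Big\{\big|\|\Phi x\|_2^2-1\big|>C\big(\sqrt{u/m}+u/m\big)\Big\}\le e^{-u}.\tag{14}$$
For $u\le m$, apply Lemma 14 to $\Theta_{2^jm}$ with parameter $u+2j$, conditionally on the factors already applied. The failure probabilities sum to at most $e^{-u}$. The relative errors sum to
$$C\sum_{j\ge1}\sqrt{(u+2j)/(2^jm)}\lesssim\sqrt{u/m}\le1,$$
which gives (14). For $u>m$, let $m'$ be the smaller of $n$ and the least power of two that is at least $u$. By the first case, the stages down to dimension $m'$ multiply the squared norm by $O(1)$, with probability at least $1-e^{-u}$. The remaining stages multiply it by at most $m'/m\le2u/m$. This proves (14).

*A general set.* We use the standard chaining argument for quadratic processes (compare [Ta, ORS]). We may assume that $X$ is finite and $w(X)^2+u\le m$. The majorizing measure theorem [Ta] gives maps $\pi_j:X\to X$, for $j\ge0$, that take at most $2^{2^j}$ values, equal the identity for large $j$, and satisfy
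$$\sup_{x\in X}\sum_{j\ge1}2^{j/2}\|\pi_jx-\pi_{j-1}x\|_2\lesssim w(X).$$
Put $\Xi=\Phi^\top\Phi-I$, $j_0=\lfloor\log_2u\rfloor$ and $j_1=\log_2m$. Apply (14) with parameter $C2^j$, polarize, and take a union bound. With probability at least $1-e^{-u}$,
$$|\langle\Xi y,y'\rangle|\lesssim\big(\sqrt{2^j/m}+2^j/m\big)\|y\|_2\|y'\|_2$$
holds for every $x\in X$ in both of the following cases:

- $j=j_0$ and $y=y'=\pi_{j_0}x$;
- $j>j_0$ and $y,y'\in\{\pi_jx\pm\pi_{j-1}x\}$.

Telescoping the quadratic form from $j_0$ to $j_1$ gives
$$\big|\|\Phi\pi_{j_1}x\|_2^2-1\big|\lesssim(w(X)+\sqrt u)/\sqrt m.$$
For $j>j_1$ we have $\|\Phi(\pi_jx-\pi_{j-1}x)\|_2\lesssim\sqrt{2^j/m}\,\|\pi_jx-\pi_{j-1}x\|_2$. Summing gives $\|\Phi(x-\pi_{j_1}x)\|_2\lesssim w(X)/\sqrt m$. Together these estimates yield
$$\sup_{x\in X}\big|\|\Phi x\|_2^2-1\big|\lesssim\frac{w(X)+\sqrt u}{\sqrt m},$$
which proves the theorem. ∎
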